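# The divergence equation and Korn's inequality on arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the bounded domains in $\mathbb R^n$ on which $\operatorname{div}v=f$ is solvable in $W^{1,p}_0$, for all $n\ge2$ and $1<p<\infty$, with no a priori assumption on the domain. They are exactly the domains that satisfy the John condition with the distance to the boundary replaced by the $p$-capacitary distance. For $p>n$ they are exactly the John domains. For $p=2$ this determines when the Stokes inf-sup condition holds. We also show that Korn's inequality has no characterization of this kind: in the plane it is not bi-Lipschitz invariant, and it can fail on Sobolev extension domains.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^n$ is a bounded domain, $n\ge2$, $1<p<\infty$ and $q=p/(p-1)$. We write $K=\mathbb R^n\setminus\Omega$, $\rho(x)=\operatorname{dist}(x,K)$ and $e(u)=\frac12(Du+Du^T)$. We study two properties of $\Omega$.

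**(Div$_p$)** There is $C_0$ such that every $f\in L^p(\Omega)$ of mean zero equals $\operatorname{div}v$ for some $v\in W_0^{1,p}(\Omega;\mathbb R^n)$ with $\|Dv\|_p\le C_0\|f\|_p$.

**(Korn$_p$)** There is $C$ such that $\inf_{A=-A^T}\|Du-A\|_p\le C\|e(u)\|_p$ for all $u\in W^{1,p}(\Omega;\mathbb R^n)$.

Property (Div$_2$) is the Babuška–Aziz inequality, or inf-sup condition. By duality, (Div$_p$) is equivalent to the Nečas inequality
$$\inf_{c\in\mathbb R}\|g-c\|_{L^q(\Omega)}\le C_0\sup\Big\{\int_\Omega g\operatorname{div}v:\ v\in C_c^\infty(\Omega;\mathbb R^n),\ \|Dv\|_p\le1\Big\},\qquad g\in L^q(\Omega).\tag{1.1}$$

### Previous results

A domain is *John* if there are $x_0\in\Omega$ and $J$ such that each $x\in\Omega$ is joined to $x_0$ by a curve $\gamma$, parametrized by arclength from $x$, with $\rho(\gamma(t))\ge t/J$.

Both properties are classical on Lipschitz domains; see for instance [B]. Acosta, Durán and Muschietti [ADM] proved them on John domains; see also [DRS]. Korn's inequality on Jones's extension domains was proved in [DM].

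The known converses assume the *separation property* of Buckley and Koskela [BK]. Under that assumption, (Div$_p$) implies the John condition by [ADM] for $p<n$ and by [JKK] for $p>n$. Jiang and Kauranen [JK] then showed that, under the same assumption, the John condition, (Div$_p$) and (Korn$_p$) are equivalent for every $p$. These equivalences fail for general domains. To my knowledge, three questions have remained open in general.

1. Which domains satisfy (Div$_p$)? (Russ [R, Question 3].)
2. Is (Korn$_2$) equivalent to (Div$_2$)? (Costabel and Dauge [CD].)
3. Is there a geometric characterization of (Korn$_p$)? ([JK, Question 1.1].)

### New results

Define the relative capacity of the complement by
$$\kappa(x,r)=\inf\Big\{r^{p-n}\int|\nabla\phi|^p:\ \phi\in C_c^\infty(B(x,2r)),\ \phi\ge1\text{ on }K\cap\overline B(x,r)\Big\}.$$
For $\eta>0$ and $x\in\Omega$, the *capacitary distance* is
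$$d_\eta(x)=\inf\{r>0:\kappa(x,r)\ge\eta\}\ \ge\rho(x).$$
This notion goes back to Maz'ya [M, Problem 8]. Hardy inequalities for it were recently proved in [CF+]; we do not use them.

**Theorem A.** *There is $\eta_0=\eta_0(n,p)>0$ such that the following are equivalent for every bounded domain $\Omega\subset\mathbb R^n$.*

*(a) (Div$_p$) holds.*

*(b) For every $\eta>0$ there are $x_0\in\Omega$ and $J\ge1$ such that each $x\in\Omega$ is joined to $x_0$ by a curve $\gamma$ in $\Omega$, parametrized by arclength from $x$, with $d_\eta(\gamma(t))\ge t/J$.*

*(c) There are $x_0\in\Omega$ and $J\ge1$ such that each $x\in\Omega$ is joined to $x_0$ by a path in $\Omega$ all of whose points $y$ satisfy $d_{\eta_0}(y)\ge|y-x|/J$.*

*The constant $C_0$ is bounded in terms of $n$, $p$ and the $J$ in (c). The $J$ in (b) is bounded in terms of $n,p,\eta,C_0$.*

Thus the capacitary John condition at any one threshold $\eta\le\eta_0$ is necessary and sufficient. This answers the first question.

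**Corollary B.**

1. *If $p>n$, then (Div$_p$) holds if and only if $\Omega$ is John. The same is true for any $p$ if $K$ is uniformly $p$-fat, that is, $\inf_{y\in K,\,r>0}\kappa(y,r)>0$.*
2. *(Div$_p$) implies (Div$_s$) for $1<s<p$.*
3. *(Div$_p$) is invariant under bi-Lipschitz homeomorphisms of $\mathbb R^n$, and (Div$_n$) under quasiconformal ones.*
4. *(Div$_p$) for one $p$ implies (Korn$_s$) for all $1<s<\infty$.*
5. *For each $p_0\in(1,n]$ there is a domain on which (Korn$_p$) holds for all $p$, while (Div$_p$) holds exactly for $p\le p_0$.*

Part 5 with $p_0<2$ answers the second question negatively. Part 1 corrects a remark in [JK, §6.1] that certain non-John domains satisfy (Div$_p$) for all $p$: the sets removed there have positive capacity when $p$ is large.

In the plane, (Div$_2$) is equivalent to Friedrichs's 1937 inequality for conjugate harmonic functions [CD, Theorem 2.1]. So Theorem A also characterizes the bounded domains on which that inequality holds.

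**Theorem C.** *For each $1<p<\infty$ there are a bounded $W^{1,p}$-extension domain $\Omega\subset\mathbb R^2$ and a bi-Lipschitz homeomorphism $\Phi$ of $\mathbb R^2$ such that (Korn$_p$) holds on $\Omega$ and fails on the extension domain $\Phi(\Omega)$. Even $\|Du\|_p\le C(\|e(u)\|_p+\|u\|_p)$ fails on $\Phi(\Omega)$.*

Hence no bi-Lipschitz invariant condition can answer the third question. This rules out the usual conditions of John, isoperimetric, capacitary, Poincaré or extension type.

### The main idea

The hard implication is (c)⇒(a). The balls supplied by (c) may meet $K$ in a set of positive measure and arbitrary topology. Cutting off around that set creates errors at every scale, and there is no room in the exponent to sum them.

We cut off the $i$-th component of a test field on long tubes parallel to the $i$-th axis. Only the $i$-th derivative of this cutoff enters the divergence, and that derivative is small. A stopping time argument with Frostman measures turns this into a gain over all scales at once.

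## 2. Preliminaries

We write $\langle f\rangle_A$ for the average of $f$ over $A$, and $M$ for the Hardy–Littlewood maximal operator.

The function $\kappa$ is upper semicontinuous, because a competitor that exceeds $1$ on $K\cap\overline B(x,r)$ remains a competitor for nearby $(x,r)$. Hence $d_\eta$ is lower semicontinuous on $\Omega$, and $\kappa(x,d_\eta(x))\ge\eta$ when $d_\eta(x)<\infty$.

Poincaré's inequality gives $|K\cap B(x,r)|\le C\kappa(x,r)r^n$. We take $\eta_0$ so small that a ball with $\kappa<\eta_0$ has at least half its measure in $\Omega$. Then
$$d_\eta\le C|\Omega|^{1/n}\qquad(\eta\le\eta_0).\tag{2.1}$$
Multiplying by a cutoff and using Poincaré's inequality also gives the following. If $\phi$ is smooth and $\phi-\langle\phi\rangle_{B(x,2r)}\ge t>0$ on $K\cap\overline B(x,r)$, then
$$t^p\kappa(x,r)\le Cr^{p-n}\int_{B(x,2r)}|\nabla\phi|^p.\tag{2.2}$$

**Lemma 2.1.** *Given $\eta,\tau>0$ there is $\eta'=\eta'(n,p,\eta,\tau)>0$ such that, if $\kappa(x,r)<\eta'$, then the set*
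$$Z_\eta(x,r)=\{y\in\overline B(x,r/2):\ y\in K\text{ or }d_\eta(y)<r/2\}$$
*is covered by open balls whose radii satisfy $\sum r_j^{n-1}\le\tau r^{n-1}$.*

*Proof.* Let $r=1$, and let $\phi$ be a competitor with $\int|\nabla\phi|^p<\eta'$. Fix a small $\alpha>0$. Suppose that $y\in\overline B(x,1/2)$ satisfies
$$\int_{B(y,t)}|\nabla\phi|^p\le\alpha t^{n-1}\quad\text{for all }t\le4.\tag{2.3}$$
Since $\phi$ is supported in $B(y,4)$, we have $|\langle\phi\rangle_{B(y,4)}|\le C\alpha^{1/p}$. For $t/2\le t'\le t\le4$, the averages over $B(y,t)$ and $B(y,t')$ differ by at most $C\alpha^{1/p}t^{1-1/p}$. So, for small $\alpha$, all these averages are at most $1/2$.

It follows that $\phi(y)\le1/2$, so $y\in\Omega$. By (2.2), $\kappa(y,t)\le C\alpha<\eta$ for $t\le1/2$. Thus $y\notin Z_\eta(x,1)$.

By Vitali's lemma, the points violating (2.3) are covered by balls with $\sum r_j^{n-1}\le5^{n-1}\eta'/\alpha$. Take $\eta'$ small. ∎

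## 3. An oscillation estimate valid on every domain

We use the local oscillation of John and Strömberg [S]:
$$\omega_\theta(g;A)=\inf\big\{t>0:\ |\{x\in A:|g(x)-c|>t\}|\le\theta|A|\text{ for some }c\in\mathbb R\big\}.$$
Put $\Lambda=13\sqrt n$. Call a ball $B(y,r)$ *$\eta$-admissible* if $y\in\Omega$ and $\Lambda r<d_\eta(y)$. For measurable $g$ on $\mathbb R^n$ define
$$g^\#_\eta=\sup_{B\ \eta\text{-admissible}}\omega_{1/4}(g;B)\,\mathbf 1_B .$$

**Proposition 3.1.** *There is $\eta_0=\eta_0(n,p)>0$ with the following property. Let $g\in L^q(\mathbb R^n)$ and $F=(F^1,\dots,F^n)\in L^q(\mathbb R^n;\mathbb R^{n\times n})$ satisfy $\partial_ig=\operatorname{div}F^i$ in $\mathcal D'(\Omega)$ for each $i$. Then for every $\delta>0$,*
$$\|g^\#_{\eta_0}\|_q\le\delta\|g\|_q+C(n,p,\delta)\|F\|_q .$$

It is essential that $\eta_0$ does not depend on $\delta$. In this section $C$ depends only on $n$ and $p$.

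### 3.1. Good cubes

By the one-third trick, there are finitely many shifted dyadic lattices such that every ball $B$ of radius $r$ lies in a cube $Q$ of one of them with side $\ell(Q)\le12r$. Fix $\theta=12^{-n}|B(0,1)|/4$. Then $\omega_{1/4}(g;B)\le\omega_\theta(g;Q)$.

Call $Q$ *good* if $\overline Q\subset B(y,r)$ for some ball with $r\le\Lambda\ell(Q)$ and $\kappa(y,r)<\eta_0$. The cube assigned to an $\eta_0$-admissible ball is good. It therefore suffices to fix one lattice and estimate $\sup_{Q\text{ good}}\omega_\theta(g;Q)\mathbf 1_Q$. All dyadic intervals and cubes below are half-open and come from this lattice.

For a finite positive measure $\mu$ on $Q$, put
$$\mathcal E_Q(\mu)=\sum_{R\subset Q\text{ dyadic}}|R|\Big(\frac{\mu(R)}{\ell(R)^{n-1}}\Big)^q .$$

**Lemma 3.2.** *For each good $Q$ there is $\sigma_Q>0$ such that every $\mu$ carried by $\{x\in Q:\operatorname{dist}(x,K)\le\sigma_Q\}$ satisfies*
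$$|Q|\Big(\frac{\mu(Q)}{\ell(Q)^{n-1}}\Big)^q\le C\eta_0^{q-1}\mathcal E_Q(\mu).$$

*Proof.* Scale so that $\ell(Q)=1$. Take a competitor $\phi$ for $\kappa(y,r)$ with $\int|\nabla\phi|^p\le C\eta_0$. For small $\sigma_Q$ we have $\phi\ge1/2$ on the indicated set. Let $I_1\mu=|\cdot|^{1-n}*\mu$. Since $|\phi|\le CI_1|\nabla\phi|$,
$$\mu(Q)\le C\eta_0^{1/p}\|I_1\mu\|_{L^q(B(y,2r))}.$$
For $p\le n$, Wolff's inequality [AH, Theorem 4.5.2] gives
$$\int_{B(y,2r)}(I_1\mu)^q\le C\int\!\!\int_0^1\Big(\frac{\mu(B(x,t))}{t^{n-p}}\Big)^{q-1}\frac{dt}t\,d\mu(x).$$
The right side is at most $C\sum_{R\subset Q}\mu(3R)^q\ell(R)^{(p-n)(q-1)}$. This is at most $C\mathcal E_Q(\mu)$, because $(p-n)(q-1)=n-(n-1)q$.

For $p>n$ the kernel is locally in $L^q$, so the left side is at most $C\mu(Q)^q\le C\mathcal E_Q(\mu)$. ∎

### 3.2. Cutting off on tubes

Let $L\ge2$ be a power of $2$, and put $G=|g|+L|F|$. Fix a direction $i$.

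An *$i$-tube* $T$ of width $w=w(T)$ is a product of dyadic intervals, the $i$-th of length $Lw$ and the others of length $w$. Two $i$-tubes are nested or disjoint. Put
$$h(T)=\sup\{\langle G\rangle_{3T'}:\ T'\supset T\text{ an $i$-tube}\}.$$
An *$i$-column of $Q$* is a product of dyadic intervals contained in $Q$, the $i$-th of length $\ell(Q)$ and the others of length $w=\ell(Q)/L^2$. An *$i$-tube of $Q$* is an $i$-tube contained in such a column.

Given $z>0$, define the *$z$-cost* of a column to be $zw^{n-1}$, and that of a tube $T$ of $Q$ to be $(z+h(T))w(T)^{n-1}$.

Fix $1<a<b<q$, let $\beta=1/a-1/b$, and put
$$E(Q)=L^{-\beta}\langle|g|^b\rangle_Q^{1/b}+L^2\langle|F|^b\rangle_Q^{1/b},\qquad \varepsilon=\frac{\theta}{2n(n+1)}.$$

**Lemma 3.3.** *Suppose that, for every $i$, the set $K\cap Q$ is covered by finitely many $i$-columns and $i$-tubes of $Q$ of total $z$-cost at most $\varepsilon z\ell(Q)^{n-1}$. Then $\omega_\theta(g;Q)\le C_1(z+E(Q))$, where $C_1=C_1(n,p)$.*

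*Proof.* Scale so that $\ell(Q)=1$, and put $\sigma=L^{-2}$. Call a column *free* if it is not used in the cover for its direction. In each direction, the columns that are not free have total measure at most $\varepsilon$.

For each tube $T$ of the $i$-th cover choose $\chi_T\in C_c^\infty(3T)$ with
$$0\le\chi_T\le1,\qquad \chi_T=1\text{ on }2T,\qquad|\nabla\chi_T|\le\frac C{w(T)},\qquad|\partial_i\chi_T|\le\frac C{Lw(T)}.$$
Let $\psi_i=\prod_T(1-\chi_T)$. If a test function is supported in the interior of a free $i$-column, its product with $\psi_i$ is supported in $\Omega$. Hence, in the interior of every free $i$-column,
$$\partial_ig=\operatorname{div}H^i+f_i,\qquad H^i=\psi_iF^i+(1-\psi_i)g\,\mathbf e_i,\qquad f_i=g\,\partial_i\psi_i-F^i\cdot\nabla\psi_i.\tag{3.1}$$
Since $|T|=Lw(T)^n$ and $w(T)\le L^{-2}$, we have
$$\int|f_i|\le C\sum_Tw(T)^{n-1}h(T)\le Cz,\qquad|\{\psi_i\ne1\}|\le\frac CL\sum_Tw(T)^{n-1}\le\frac CL.\tag{3.2}$$
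By Hölder's inequality,
$$\|(1-\psi_i)g\|_{L^a(Q)}+\|H^i\|_{L^a(Q)}\le CE(Q).\tag{3.3}$$

Divide $Q$ into cubes $S$ of side $\sigma$. Let $\varphi_S\in C_c^\infty(\operatorname{int}S)$ be translates of one probability density with $\varphi_S\le C\sigma^{-n}$ and $|\nabla\varphi_S|\le C\sigma^{-n-1}$. Put $g_S=\int g\varphi_S$.

Suppose that $S$ and $S'$ lie in the same free $i$-column $P$. Then $\varphi_S-\varphi_{S'}=\partial_i\zeta$, where $\zeta\in C_c^\infty(\operatorname{int}P)$, $|\zeta|\le C\sigma^{1-n}$ and $|\nabla\zeta|\le C\sigma^{-n}$. Testing (3.1) with $\zeta$ gives
$$|g_S-g_{S'}|\le C\big(\langle(1-\psi_i)|g|\rangle_S+\langle(1-\psi_i)|g|\rangle_{S'}+L^2\langle|F|\rangle_P+\langle|f_i|\rangle_P\big).\tag{3.4}$$

Next suppose that all $n$ columns through $S$ are free, and let $t=\max(\frac a{a-1},n+1)$. By [B], every $\xi$ on $S$ with $|\xi|\le2$ and mean zero is the divergence of some $v\in W_0^{1,t}(S)$ with $\langle|Dv|^t\rangle_S\le C$. By Morrey's inequality, $|v|\le C\sigma$. Test (3.1) with $v_i$, sum over $i$, and take the supremum over $\xi$. This gives
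$$\langle|g-g_S|\rangle_S\le C\langle|g-\langle g\rangle_S|\rangle_S\le C\sum_i\big(\langle|H^i|^a\rangle_S^{1/a}+\langle|f_i|\rangle_S\big).\tag{3.5}$$

Now choose $x,y\in Q$ independently and uniformly, and put $x^j=(y_1,\dots,y_j,x_{j+1},\dots,x_n)$ for $0\le j\le n$. Each $x^j$ is uniform in $Q$, and $x^{j-1},x^j$ lie in the same $j$-column. Let $\mathcal G$ be the event that all columns through all the $x^j$ are free. Its complement has probability at most $n(n+1)\varepsilon=\theta/2$.

On $\mathcal G$, compare $g(x)$ with $g(y)$ through the numbers $g_S$ for the cubes containing $x^0,\dots,x^n$. By (3.2)–(3.5),
$$\mathbb E\big[\mathbf 1_{\mathcal G}|g(x)-g(y)|\big]\le C(z+E(Q)).$$
For large $C_1$, the event $|g(x)-g(y)|>C_1(z+E(Q))$ therefore has probability at most $\theta$. Fubini's theorem gives a suitable constant $c=g(y)$. ∎

### 3.3. Frostman measures and stopping cubes

For a good cube put $z(Q)=\omega_\theta(g;Q)/(3C_1)$. Cubes with $z(Q)\le E(Q)$ are harmless, since the maximal theorem gives
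$$\big\|\sup_QE(Q)\mathbf 1_Q\big\|_q\le CL^{-\beta}\|g\|_q+CL^2\|F\|_q.\tag{3.6}$$
If $z(Q)>E(Q)$, the hypothesis of Lemma 3.3 with $z=z(Q)$ must fail in some direction $i$.

Fix $i$, and a finite family $\mathcal F$ of good cubes with $z(Q)>E(Q)$ for which it fails in direction $i$. We will prove
$$\int\max_{Q\in\mathcal F}z(Q)^q\mathbf 1_Q\le\frac CL\|G\|_q^q.\tag{3.7}$$
By monotone convergence and (3.6), this gives
$$\|g^\#_{\eta_0}\|_q\le C(L^{-1/q}+L^{-\beta})\|g\|_q+CL^2\|F\|_q,$$
and Proposition 3.1 follows by taking $L$ large. From now on all tubes and columns have direction $i$.

Let $K'$ be the union of the tubes of width $w_0$ that meet $K$. Choose $w_0$ so small that, for every $Q\in\mathcal F$, we have $w_0\le\ell(Q)/L^2$ and Lemma 3.2 applies to measures on $K'\cap Q$.

For each $Q\in\mathcal F$ there is a measure $\nu_Q$ on $K'\cap Q$, with bounded density, such that
$$\nu_Q(Q)=\varepsilon z(Q)\ell(Q)^{n-1},\qquad \nu_Q(P)\le\text{the $z(Q)$-cost of }P\tag{3.8}$$
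for every column or tube $P$ of $Q$.

This is Frostman's construction. On each tube of $Q$ of width $w_0$ that meets $K$, spread uniformly a mass equal to its cost. Pass successively to the wider tubes of $Q$, and finally to the columns. Whenever one of them has mass exceeding its cost, scale the measure on it down to equality.

At the end, the maximal tubes or columns whose mass equals their cost cover $K\cap Q$. So the total mass exceeds $\varepsilon z(Q)\ell(Q)^{n-1}$, and we scale it down to this value. The bound for tubes narrower than $w_0$ follows from uniformity and the monotonicity of $h$.

Go through $\mathcal F$ in order of decreasing size. *Select* $Q$ if no previously selected cube contains it. Otherwise let $P$ be the smallest previously selected cube containing $Q$, and select $Q$ if
$$z(Q)\ge2z(P)\quad\text{and}\quad\nu_Q(Q)\ge2\nu_P(Q).\tag{3.9}$$
Let $\mathcal S$ be the selected family. For a dyadic cube $R$ contained in a selected cube, let $\pi R$ be the smallest selected cube containing $R$, possibly $R$ itself. Put
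$$\Theta(R)=\frac{\nu_{\pi R}(R)}{\ell(R)^{n-1}},\qquad X=\sum_R|R|\,\Theta(R)^q,\qquad Y=\sum_{Q\in\mathcal S}|Q|\,z(Q)^q .$$
The densities are bounded, so $X<\infty$.

For selected $Q$ we have $\Theta(Q)=\varepsilon z(Q)$. For unselected $Q\in\mathcal F$, the failure of (3.9) gives $\varepsilon z(Q)\le2\max(\Theta(\pi Q),\Theta(Q))$. So the left side of (3.7) is at most $CX$.

We claim that
$$Y\le C\eta_0^{q-1}X,\tag{3.10}$$
$$X\le CY+\frac CL\|G\|_q^q.\tag{3.11}$$
For $\eta_0$ small, depending only on $n$ and $p$, these imply (3.7).

### 3.4. Proof of (3.10)

For $Q\in\mathcal S$, let $Q'$ run over the maximal selected cubes strictly inside $Q$. By (3.9), $t_{Q'}=\nu_Q(Q')/\nu_{Q'}(Q')\le1/2$. Define, from small cubes to large,
$$\mu_Q=\nu_Q|_{Q\setminus\bigcup Q'}+\sum_{Q'}t_{Q'}\mu_{Q'}.$$
By induction, $\mu_Q$ is carried by $K'\cap Q$, has bounded density, and satisfies $\mu_Q(R)=\nu_Q(R)$ whenever $\pi R=Q$. Every other dyadic $R\subset Q$ lies in some $Q'$. Thus
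$$\mathcal E_Q(\mu_Q)=\sum_{\pi R=Q}|R|\,\Theta(R)^q+\sum_{Q'}t_{Q'}^q\,\mathcal E_{Q'}(\mu_{Q'}).$$
Summing over $\mathcal S$ and absorbing the last term gives $\sum_{\mathcal S}\mathcal E_Q(\mu_Q)\le2X$. Since $\mu_Q(Q)=\varepsilon z(Q)\ell(Q)^{n-1}$, Lemma 3.2 gives (3.10).

### 3.5. Proof of (3.11)

Let $\mathcal R_\lambda=\{R:2z(\pi R)<\lambda<\Theta(R)\}$. Then
$$X=\sum_R|R|\min\big(\Theta(R),2z(\pi R)\big)^q+\int_0^\infty q\lambda^{q-1}\sum_{R\in\mathcal R_\lambda}|R|\,d\lambda .$$
Since $|R|\Theta(R)=\ell(R)\nu_{\pi R}(R)$, the first sum is at most
$$\sum_{Q\in\mathcal S}(2z(Q))^{q-1}\,2\ell(Q)\nu_Q(Q)\le CY.$$

Let $\mathcal M$ be the uncentered maximal operator over boxes homothetic to the tubes. By a linear change of variables, its norm on $L^q$ does not depend on $L$. So it remains to show that
$$\sum_{R\in\mathcal R_\lambda}|R|\le\frac CL\,|\{\mathcal MG>\lambda/2\}|.\tag{3.12}$$

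Let $R\in\mathcal R_\lambda$ and $Q=\pi R$. If $\ell(R)\ge\ell(Q)/L^2$, covering $R$ by columns gives $\Theta(R)\le z(Q)$, which is impossible. So $\ell(R)<\ell(Q)/L^2$, and the tube $T\supset R$ of width $\ell(R)$ is a tube of $Q$. By (3.8), $\lambda<z(Q)+h(T)$. Hence $h(T)>\lambda/2$.

Since $G\in L^q$, the tube $T$ lies in a maximal tube $T^*$ with $h(T^*)>\lambda/2$. These maximal tubes are disjoint and lie in $\{\mathcal MG>\lambda/2\}$. Comparison with the parent tube gives $h(T^*)\le2^n\lambda$.

Fix such a $T^*$, of width $w$. For $Q\in\mathcal S$, let $\Sigma_Q$ be the sum of $|R|$ over the $R\in\mathcal R_\lambda$ with $R\subset T^*$ and $\pi R=Q$. Each term satisfies $|R|\le\ell(R)\nu_Q(R)/\lambda$. Summing over the dyadic sizes,
$$\Sigma_Q\le\frac2\lambda\,\nu_Q(T^*)\min\big(w,\ell(Q)/L^2\big).\tag{3.13}$$
Consider only those $Q$ with $\Sigma_Q>0$. They satisfy $z(Q)<\lambda/2$.

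*Case 1: $w<\ell(Q)/L^2$.* Then $T^*$ is a tube of $Q$, and $Q$ is the smallest selected cube containing $T^*$. So there is at most one such $Q$. By (3.8) and (3.13), $\Sigma_Q\le Cw^n=C|T^*|/L$.

*Case 2: $w\ge\ell(Q)/L^2$.* Put $m=\min(w,\ell(Q))$. The box $T^*\cap Q$ has cross-section $m^{n-1}$ and length at least $\ell(Q)/L$. Covering it by columns gives $\nu_Q(T^*)\le z(Q)m^{n-1}$. Thus
$$\Sigma_Q\le\frac{2z(Q)}{\lambda L}\,|T^*\cap Q|.$$
By (3.9), $z$ at least doubles along nested selected cubes. Hence $\sum_{Q\in\mathcal S,\ z(Q)<\lambda/2}z(Q)\mathbf 1_Q\le\lambda$, and Case 2 contributes at most $2|T^*|/L$ in total.

Summing over $T^*$ proves (3.12), and with it Proposition 3.1. ∎

## 4. Proof of Theorem A: (c) implies (a)

The next lemma is a good-$\lambda$ argument of Fefferman–Stein and Strömberg type.

**Lemma 4.1.** *Suppose that (c) holds with some $\eta\le\eta_0$ in place of $\eta_0$. Let $1<s<\infty$ and $f\in L^s(\Omega)$. Then there is a constant $c$ such that $g=(f-c)\mathbf 1_\Omega$ satisfies $\|g\|_s\le C(n,s,J)\|g^\#_\eta\|_s$.*

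*Proof.* Let $B_0=B(x_0,d_\eta(x_0)/(2\Lambda))$, and let $c$ be a median of $f$ on $B_0\cap\Omega$. Then each of $\{g>0\}$ and $\{g<0\}$ fills at most half of $B_0$.

Fix $0<\lambda<\mu<2\lambda$ and $t>0$. Let $x\in\Omega\setminus\{x_0\}$ be a density point of $\{g>2\lambda\}$. Take the path from (c); we may assume that it does not return to $x$. Consider the balls $B(y,|y-x|/(2J\Lambda))$ along the path. On reaching $x_0$, enlarge the ball continuously to $B_0$. This is a continuous family of admissible balls $B$, each with $x\in3J\Lambda B$.

The fraction of $B$ on which $g>\mu$ tends to $1$ at the start of the family, and is at most $1/2$ at the end. So it equals $1/2$ for some $B$.

If $\omega_{1/4}(g;B)\ge t$, then $B\subset\{g^\#_\eta\ge t\}$. Otherwise there is $c'$ with $|g-c'|\le t$ on three quarters of $B$. That part of $B$ meets both $\{g>\mu\}$ and $\{g\le\mu\}$, so $|g-\mu|\le2t$ on it.

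In both cases $M\mathbf 1_A(x)\ge c(n,J)>0$, where $A=\{g^\#_\eta\ge t\}\cup\{|g-\mu|\le2t\}$. The weak $(1,1)$ inequality gives $|\{g>2\lambda\}|\le C|A|$.

Let $N$ be a positive integer and $t=\lambda/(5N)$. There are $N$ disjoint intervals $[\mu-2t,\mu+2t]$ in $(\lambda,2\lambda)$. Choose the one whose preimage under $g$ has least measure. Arguing in the same way for $-g$, we get
$$|\{|g|>2\lambda\}|\le C\,|\{g^\#_\eta\ge\lambda/(5N)\}|+\frac CN\,|\{|g|>\lambda\}|,$$
with $C=C(n,J)$. Integrate against $\lambda^{s-1}d\lambda$, and take $N$ large to absorb the last term. ∎

Now assume (c), and let $f\in L^q(\Omega)$. By Hahn–Banach there is $F\in L^q(\Omega;\mathbb R^{n\times n})$ with $\partial_if=\operatorname{div}F^i$ in $\Omega$, whose norm equals the supremum in (1.1) for $f$. Extend $F$ by zero. With $g$ as in Lemma 4.1, Proposition 3.1 gives
$$\|g\|_q\le C(n,p,J)\big(\delta\|g\|_q+C(n,p,\delta)\|F\|_q\big).$$
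Taking $\delta$ small proves (1.1), and hence (a). ∎

Clearly (b) implies (c). It remains to prove that (a) implies (b).

## 5. Proof of Theorem A: (a) implies (b)

The idea is that (Div$_p$) forces exponential volume growth in the metric $ds/d_\eta$, whereas Euclidean volume grows polynomially.

We may assume that $\eta\le\eta_0$. Let $\eta'\le\eta$ be given by Lemma 2.1 for $\eta$ and a small $\tau=\tau(n)$, fixed in Step 4. Let $\eta''\le\eta'$ be given by the same lemma for $\eta'$ and $40^{-n}/2$. Write $d=d_{\eta''}$. Constants may now depend on $n,p,\eta,C_0$.

If $d(x)>r$, the set
$$A(x,r)=\{a\in\Omega\cap B(x,r/40):\ d_{\eta'}(a)\ge r/2\}$$
contains $x$. By Lemma 2.1, it has measure at least $c_nr^n$.

**Step 1: exponential growth.** We begin with a pointwise Hardy inequality in the manner of Hajłasz [H]. Let $v\in C_c^\infty(\Omega)$, $x\in\Omega$ and $B=B(x,2d(x))$. Since $\kappa(x,d(x))\ge\eta''$, (2.2) applied to $\pm v$ gives $|\langle v\rangle_B|\le Cd(x)\langle|\nabla v|^p\rangle_B^{1/p}$. Also $|v(x)-\langle v\rangle_B|\le Cd(x)M|\nabla v|(x)$. So $|v|/d\le C(M|\nabla v|^p)^{1/p}$, and the weak $(1,1)$ inequality yields
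$$\int_E\frac{|v|}d\le C\|\nabla v\|_p|E|^{1/q}\qquad(E\subset\Omega\text{ measurable}).\tag{5.1}$$
Combining a Hardy inequality with (Div$_p$) is an idea from [DMRT, JKK].

Suppose that $d(x)>r$. Let $k(y)$ be the infimum of $\int_\gamma ds/d$ over polygonal paths in $\Omega$ from $A(x,r)$ to $y$. Then $k$ is locally Lipschitz, and $|\partial_ik|\le1/d$ almost everywhere. Put $V(t)=|\{y\in\Omega:k(y)<t\}|$.

Apply (1.1) to $g=\min(1,(t+1-k)_+)$, integrate by parts, and use (5.1). If $V(t+1)\le|\Omega|/2$, this gives $V(t)\le C(V(t+1)-V(t))$. Hence there is $c>0$ such that, for every positive integer $N$,
$$V(N)>|\Omega|/2\qquad\text{or}\qquad V(N)\ge c_n(1+c)^{N-1}r^n.\tag{5.2}$$

**Step 2: from paths to chains.** A *chain* is a finite sequence of balls $B(x_j,r_j)$ with
$$\kappa(x_j,r_j)<\eta',\qquad \tfrac12\le r_{j+1}/r_j\le2,\qquad|x_{j+1}-x_j|\le r_j/10 .$$

Suppose that $d(x),d(x')>r$, and that a path $\gamma$ joins $a\in A(x,r)$ to $a'\in A(x',r)$, with length at most $Hr$ and $\int_\gamma ds/d\le H$. We claim that a chain of at most $C(H)$ balls, with radii in $[r/C(H),r]$, joins $B(x,r)$ to $B(x',r)$.

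Parametrize $\gamma$ by arclength. Then
$$\sum_{j\ge2}\frac{|\{t:d(\gamma(t))\le2^{-j}r\}|}{2^{-j}r}\le2\int_\gamma\frac{ds}d\le2H .$$
So some term with $j\le200H+3$ is less than $1/100$. Put $\sigma=2^{-j}r$ for this $j$. Every parameter interval of length $\sigma/100$ then contains a point where $d>\sigma$. Hence a chain of at most $C(H)$ balls of radius $\sigma$ joins $B(a,\sigma)$ to $B(a',\sigma)$.

Precede this chain by $B(x,r),B(x,r/2),B(a,r/4),\dots,B(a,\sigma)$, and end it symmetrically. This proves the claim.

**Step 3: chains to a fixed ball.** Choose $N$, and then $r_*$, so that
$$c_n(1+c)^{N-1}>|B(0,2N+1)|,\qquad|B(0,(2N+1)r_*)|=|\Omega|/2 .$$
Let $r\le r_*$ and $d(x)>r$. By (5.2), $V(N)>|B(x,(2N+1)r)|$. So some path starting in $A(x,r)$ has length $2Nr$ and $\int ds/d<N$. It contains a point $x'$ with $d(x')>2r$. By Step 2, a chain of boundedly many balls, with radii comparable to $r$, joins $B(x,r)$ to $B(x',2r)$.

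Start from any $x\in\Omega$ with a radius $r_1=2^{-l}r_*<\rho(x)/2$, where $l\ge1$, and iterate. We reach a ball $B(x',r_*)$ with $d(x')>r_*$.

Fix once and for all a point $x_*$ with $d(x_*)>r_*$. By (5.2), for a bounded $N'$ the sets $\{k<N'\}$ associated with $A(x',r_*)$ and with $A(x_*,r_*)$ both have measure greater than $|\Omega|/2$. So they meet. This gives a path between the two sets $A$ with $\int ds/d<2N'$. By (2.1) its length is at most $Cr_*$, so Step 2 applies once more.

Altogether we obtain a chain $B_1=B(x,r_1),\dots,B_m=B(x_*,r_*)$ with
$$r_1+\dots+r_j\le Cr_j\qquad(1\le j\le m).\tag{5.3}$$
Put $B_{m+1}=B_m$.

**Step 4: from chains to curves.** For $y\in\frac1{10}B_j$ and $y'\in\frac1{10}B_{j+1}$, the segment $[y,y']$ lies in $\frac12B_j$. Call the pair *bad* if this segment meets $Z_\eta(x_j,r_j)$.

If a segment meets $B(z,t)$, one of its endpoints is within $2t$ of the line through $z$ and the other endpoint. For independent uniform $y,y'$, this has probability at most $C_n(t/r_j)^{n-1}$. So, for $\tau(n)$ small, Lemma 2.1 shows that a pair is bad with probability at most $1/8$.

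Call $y'\in\frac1{10}B_{j+1}$ *safe* if it forms a bad pair with at most half of $\frac1{10}B_j$. At least three quarters of the points are safe. Declare all points of $\frac1{10}B_1$ safe.

Fix a safe point $x_0=y_{m+1}\in\frac1{10}B_{m+1}$. This choice does not depend on $x$. Then choose $y_m,\dots,y_1$ in turn, so that each $y_j\in\frac1{10}B_j$ is safe and $(y_j,y_{j+1})$ is not bad.

The segment $[y_j,y_{j+1}]$ lies in $\Omega$, has length at most $r_j$, and $d_\eta\ge r_j/2$ on it. On $[x,y_1]$ we have $d_\eta\ge\rho\ge r_1$. By (5.3), the polygon $x,y_1,\dots,y_{m+1}$ satisfies (b). ∎

**Remark.** Property (a) was used only to obtain (5.2). For $p>n$ and small $\eta''$ we have $d=\rho$. In that case (5.2) also follows from the improved Poincaré inequality $\inf_c\|g-c\|_s\le C\|\rho\nabla g\|_s$, for any one $s\in[1,\infty)$. So that inequality implies the John condition on every bounded domain. This was proved under the separation property in [JKK].

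## 6. Proof of Corollary B

**1.** Suppose that $K$ is uniformly $p$-fat. For $p>n$ this is automatic, by Morrey's inequality. Let $y\in K$ be nearest to $x\in\Omega$. Multiplying a competitor by a cutoff gives $\kappa(y,\rho(x))\le C\kappa(x,2\rho(x))$. Hence $\rho\le d_\eta\le2\rho$ for small $\eta$, and (b) is the John condition.

**2.** With subscripts indicating the exponent, Hölder's inequality gives $\kappa_s^{1/s}\le C\kappa_p^{1/p}$. So (b) for $p$ implies (c) for $s$.

**3.** In both cases the map $\Phi$ and its inverse are quasisymmetric. Given $y$ and $r'$, let $r$ be the least radius with $\Phi^{-1}(\overline B(\Phi y,r'))\subset\overline B(y,r)$. Then $\Phi(B(y,2r))\subset B(\Phi y,Cr')$. Compose a competitor with $\Phi^{-1}$, multiply by a cutoff, and mollify. This gives $\kappa_{\Phi(\Omega)}(\Phi y,r')\le C\kappa_\Omega(y,r)$.

Use (b) for $\Omega$ with $\eta=\eta_0/C$. By quasisymmetry, there is $c>0$ such that $0<r'\le c|\Phi y-\Phi x|$ implies $r<|y-x|/J$. So the image curves satisfy (c).

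**4.** Fix $1<t<s$. We use the theorem of Cagnetti, Chambolle and Scardia [CCS]: for a ball $B$ and $w\in GSBD^t(B)$ with jump set $J_w$, there are a set $E\subset B$ and a skew matrix $A$ such that
$$|E|\le C\mathcal H^{n-1}(J_w)^{n/(n-1)},\qquad\int_{B\setminus E}|\nabla w-A|^t\le C\int_B|e(w)|^t,$$
where $C=C(n,t)$.

Let $u\in W^{1,s}(\Omega;\mathbb R^n)$, and let $B$ be an $\eta$-admissible ball of radius $r$. If $\eta$ is small, Lemma 2.1 covers the compact set $K\cap\overline B$ by a finite union $U$ of balls with $\sum r_j^{n-1}\le\tau r^{n-1}$, where $\tau$ is as small as we please. The function $w=u\mathbf 1_{B\setminus U}$ belongs to $SBV(B)\cap GSBD^t(B)$, and its jump set lies in $\partial U$.

So we can arrange that $|E\cup U|\le|B|/8$. By Chebyshev's inequality, for every constant $c$,
$$\big((\partial_ju_i-c)\mathbf 1_\Omega\big)^\#_\eta\le C\big(M(|e(u)|^t\mathbf 1_\Omega)\big)^{1/t}.$$
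Theorem A(b) and Lemma 4.1 now give a constant matrix $A$ with $\|Du-A\|_s\le C\|e(u)\|_s$. The symmetric part of $A$ then has $L^s(\Omega)$ norm at most $C\|e(u)\|_s$, so it can be discarded.

**5.** We adapt the punctured domains of [BK, JK]. Take a compact $E\subset B(0,1)$ with $0<\mathcal H^{n-p_0}(E)<\infty$. It has zero $p$-capacity exactly when $p\le p_0$ [HKM, Theorems 2.26 and 2.27].

For $k\ge2$ choose a finite $4^{-k}$-net in the sphere $\Gamma_k=\{|x|=1-2^{-k}\}$. Let $\Omega$ be the unit ball $B$ minus all the sets $z+4^{-k}E$, with $z$ in the $k$-th net.

The removed set is relatively closed and $\mathcal H^{n-1}$-null. So $\Omega$ is a domain, $W^{1,p}(\Omega)=W^{1,p}(B)$, and (Korn$_p$) holds for all $p$. For $p\le p_0$ we also have $W_0^{1,p}(\Omega)=W_0^{1,p}(B)$, so (Div$_p$) holds.

For $p>p_0$ there is $\eta>0$ such that $d_\eta\le2\cdot4^{-k}$ on $\Gamma_k\cap\Omega$ for every $k$. For large $k$, a curve to $x_0$ from a point with $|x|>1-2^{-k-1}$ must cross $\Gamma_k$, and it does so after length at least $2^{-k-1}$. So (b) fails. ∎

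## 7. Proof of Theorem C

We build a joint between two squares out of many bars, each of which contains two small copies of the joint. If the axes of the bars pass through one point, the joint acts as a hinge. If they are in general position, it is stiff.

### 7.1. Construction

Let
$$S=[-1,1]^2,\qquad S^\pm=(-1,1)^2\pm(0,2),\qquad D_0=(-1,1)\times(-3,3),\qquad O=(0,-\tfrac32).$$
Let $N\ge3$ be large, depending on $p$. Put $s=1/(100N)$ and $a_j=j/(4N)$ for $1\le j\le N$. Define
$$P_j^-=\tilde P_j^-=(a_j,-\tfrac12),\qquad P_j^+=(2a_j+a_j^2,\tfrac12),\qquad\tilde P_j^+=(2a_j,\tfrac12),$$
$$\sigma_j^\pm(x)=P_j^\pm+s(x-O),\qquad\tilde\sigma_j^\pm(x)=\tilde P_j^\pm+s(x-O).$$
Let $f_j$ be the continuous function equal to $a_j$ on $[-1,-\frac14]$, equal to $2a_j+a_j^2$ on $[\frac14,1]$, and affine in between. Put
$$W=S^-\cup S^+\cup\bigcup_j\{x:\ |x_2|\le1,\ |x_1-f_j(x_2)|<s\}.$$
The $N$ bars have disjoint closures, and the $j$-th contains $\sigma_j^\pm(D_0)$. With $\sigma$ running over the $2N$ maps $\sigma_j^\pm$, define the domains
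$$D_{m+1}=W\setminus\bigcup_\sigma\sigma(S\setminus D_m).$$

The set $G=W\setminus\bigcup_\sigma\sigma(S)$ has $N+2$ components, all Lipschitz polygons:

- a *lower comb*, containing $S^-$ and every $\sigma_j^-(S^-)$;
- an *upper comb*, containing $S^+$ and every $\sigma_j^+(S^+)$;
- $N$ *links*, the $j$-th containing $\sigma_j^-(S^+)$ and $\sigma_j^+(S^-)$.

There is a bi-Lipschitz homeomorphism $\Psi$ of $\mathbb R^2$, equal to the identity off $S$, with $\Psi\circ\sigma=\tilde\sigma$ on $\overline{D_0}$ for each $\sigma$. For instance, take
$$\Psi(x)=\big(x_1+\chi(x_2)(\zeta(x_1)-x_1),\ x_2\big).$$
Here $\zeta$ is an increasing piecewise affine homeomorphism, equal to the identity off $[-1,1]$, with $\zeta(t)=t-a_j^2$ for $|t-2a_j-a_j^2|\le s$. The Lipschitz cutoff $\chi$ takes values in $[0,1]$, equals $1$ on $[\frac14,\frac34]$, and vanishes off $[0,1]$.

Put $\Phi_0=\mathrm{id}$. Let $\Phi_{m+1}$ equal $\tilde\sigma\Phi_m\sigma^{-1}$ on each $\sigma(S)$, and $\Psi$ elsewhere. The definitions agree on the boundaries of the squares. So each $\Phi_m$ is bi-Lipschitz with the same constant as $\Psi$, and is the identity off $S$. Put $\tilde D_m=\Phi_m(D_m)$.

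Finally, let $Q=(0,10)\times(-10,0)$ and $\tau_m(x)=2^{-m}(x+(10,1))$. Put
$$\Omega=Q\cup\bigcup_{m\ge1}\tau_m(D_m).$$
Note that $\tau_m(S^-)\subset Q$. Let $\Phi$ equal $\tau_m\Phi_m\tau_m^{-1}$ on each $\tau_m(S)$, and the identity elsewhere. Then $\Phi$ is bi-Lipschitz.

### 7.2. Korn's inequality fails on $\Phi(\Omega)$

Write $x^\perp=(-x_2,x_1)$. We construct $u_m\in W^{1,\infty}(\tilde D_m;\mathbb R^2)$ with $u_m=0$ on $S^-$ and $u_m=(x-O)^\perp$ on $S^+$. Let $u_0$ be any such Lipschitz field. Define
$$u_{m+1}(x)=\begin{cases}0&\text{on }\Psi(\text{lower comb}),\\ 2s\,u_m((\tilde\sigma_j^-)^{-1}x)&\text{in }\tilde\sigma_j^-(S),\\ 2(x-\tilde P_j^-)^\perp&\text{on }\Psi(j\text{-th link}),\\ 2(x-\tilde P_j^-)^\perp-s\,u_m((\tilde\sigma_j^+)^{-1}x)&\text{in }\tilde\sigma_j^+(S),\\ (x-O)^\perp&\text{on }\Psi(\text{upper comb}).\end{cases}$$
The pieces match because $2\tilde P_j^--\tilde P_j^+=O$. We have $\|u_{m+1}\|_\infty\le C+2s\|u_m\|_\infty$ and
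$$\int|e(u_{m+1})|^p=N(2^p+1)s^2\int|e(u_m)|^p .$$
For large $N$, the $u_m$ are therefore uniformly bounded and $\|e(u_m)\|_p\to0$.

Let $v_m=2^{-m}u_m\circ\tau_m^{-1}$ on $\tau_m(\tilde D_m)$, and $v_m=0$ elsewhere in $\Phi(\Omega)$. Then $\|e(v_m)\|_p^p+\|v_m\|_p^p=o(4^{-m})$. But $Dv_m$ is zero on $Q$ and is a fixed nonzero matrix on $\tau_m(S^+)$. So $\inf_A\|Dv_m-A\|_p^p\ge c\,4^{-m}$, and both inequalities fail.

### 7.3. Korn's inequality holds on $\Omega$

It suffices to prove (Korn$_p$) on $D_m$ with a constant independent of $m$. Indeed, for every skew $A$ this gives
$$\int_{\tau_mD_m}|Du-A|^p\le C\int_{\tau_mD_m}|e(u)|^p+C\int_{\tau_mS^-}|Du-A|^p.$$
We then sum over $m$, with $A$ supplied by Korn's inequality on $Q$.

Fix $m$ and $u\in W^{1,p}(D_m;\mathbb R^2)$. Let $w$ run over compositions of $|w|\le m$ maps $\sigma$. The *children* of $w$ are the maps $w'=w\circ\sigma$, when $|w|<m$. Put $G_w=w(G)$ if $|w|<m$, and $G_w=w(D_0)$ if $|w|=m$. These subsets of $D_m$ cover it up to a null set, with overlap at most $2$.

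Let $R_w^\pm$ be the best $L^p$ approximation to $u$ on $w(S^\pm)$ by an infinitesimal rigid motion. Put
$$\delta_w=s^{-|w|}\|R_w^+-R_w^-\|_{L^\infty(wD_0)},\qquad \epsilon_w=s^{-2|w|/p}\|e(u)\|_{L^p(G_w)}.$$
Below, $C$ depends only on $p$, and $C_N$ only on $p$ and $N$. We claim that
$$\delta_w^p\le\frac{Cs^p}N\sum_{w'\text{ child of }w}\delta_{w'}^p+C_N\epsilon_w^p.\tag{7.1}$$

For $|w|=m$ this follows from Korn's inequality on $D_0$. Otherwise rescale so that $w=\mathrm{id}$. Write $\Delta_w=R_w^+-R_w^-$. Korn's inequality on the components of $G$ gives, for every $j$,
$$\|\Delta_{\mathrm{id}}-\Delta_{\sigma_j^-}-\Delta_{\sigma_j^+}\|_{L^\infty(D_0)}\le C_N\epsilon_{\mathrm{id}}.\tag{7.2}$$
For a rigid motion $R$ define
$$\lambda_j(R)=R(P_j^-)\cdot(P_j^+-P_j^-)=R(P_j^+)\cdot(P_j^+-P_j^-).$$
Since $P_j^\pm\in\sigma_j^\pm(D_0)$, (7.2) gives
$$|\lambda_j(\Delta_{\mathrm{id}})|\le2s(\delta_{\sigma_j^-}+\delta_{\sigma_j^+})+C_N\epsilon_{\mathrm{id}}.$$
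If $R(x)=t+\alpha(x-(0,-\frac12))^\perp$, then $\lambda_j(R)=t_2+(\alpha+t_1)a_j+t_1a_j^2$. The coefficients of this quadratic polynomial determine $R$. By convergence of Riemann sums,
$$\|R\|_{L^\infty(D_0)}^p\le\frac CN\sum_j|\lambda_j(R)|^p,$$
with $C$ independent of $N\ge3$. This proves (7.1).

Choose $N$ so large that $Cs^{p-2}/N=100Cs^{p-1}\le1/2$. Multiply (7.1) by $s^{2|w|}$ and sum over $w$. This gives
$$\sum_ws^{2|w|}\delta_w^p\le C_N\|e(u)\|_p^p.\tag{7.3}$$

Put $A_w=DR_w^-$ and $\beta_w=\epsilon_w+\sum_{w'}\delta_{w'}$. Korn's inequality on the components of $G_w$ also gives
$$|A_{w'}-A_w|\le C_N\beta_w,\qquad\int_{G_w}|Du-A_w|^p\le C_Ns^{2|w|}\beta_w^p.\tag{7.4}$$
Define
$$x_k^p=\sum_{|w|=k}s^{2k}|A_w-A_{\mathrm{id}}|^p,\qquad y_k^p=\sum_{|w|=k}s^{2k}\beta_w^p .$$
Then $x_0=0$ and $x_{k+1}\le(2Ns^2)^{1/p}(x_k+C_Ny_k)$, where $2Ns^2<1$. Hence, by (7.3),
$$\sum_kx_k^p\le C_N\sum_ky_k^p\le C_N\|e(u)\|_p^p.$$
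Together with (7.4), this gives $\|Du-A_{\mathrm{id}}\|_p\le C_N\|e(u)\|_p$, uniformly in $m$.

### 7.4. The extension property

Let $u\in W^{1,p}(D_m)$ be scalar. Repeat the definitions of §7.3 with constants in place of rigid motions and $\nabla u$ in place of $e(u)$. Poincaré's inequality gives (7.2), which now implies (7.1) directly. So (7.3) holds.

For each $w$ choose $v_w\in W^{1,p}(wD_0)$, equal to $u$ on $wS^\pm$, with
$$\int|\nabla v_w|^p\le Cs^{2|w|}(\epsilon_w+\delta_w)^p.$$
If $|w|=m$, take $v_w=u$. Otherwise reflect $u$ into $wS$ from above and from below, and interpolate with a cutoff.

Let $|w|<m$. The function $u_w$ equal to $u$ on $G_w$, and to $v_{w'}$ on each child square $w'S$, belongs to $W^{1,p}(wW)$. Extend $u_w-v_w$ by zero outside $wS$. The remaining set $w(S\setminus W)$ consists of $N+1$ disjoint polygons. So this function extends to some $\phi_w\in W^{1,p}(\mathbb R^2)$ that vanishes off $wS$ and satisfies
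$$\|\nabla\phi_w\|_p\le C_N\|\nabla(u_w-v_w)\|_{L^p(wW)}.$$
Put $\phi_w=0$ if $|w|=m$.

Let $U=v_{\mathrm{id}}+\sum_w\phi_w$. By telescoping, $U=v_w+\phi_w$ on $wS\setminus\bigcup_{w'}w'S$. Thus $U$ extends $u$ to $D_0$, and (7.3) gives $\|\nabla U\|_{L^p(D_0)}\le C_N\|\nabla u\|_{L^p(D_m)}$.

Now let $u\in W^{1,p}(\Omega)$. After subtracting an extension of $u|_Q$, we may assume that $u=0$ on $Q$. Extend $u$ to each $\tau_m(D_0)$ as above. Then extend it by reflection and cutoff to a function supported in $\tau_m([-2,2]\times[-1,4])$. The bounds are uniform in $m$ by Poincaré's inequality, since $u=0$ on $\tau_m(S^-)$. These rectangles are disjoint, so the sum of the extensions is a bounded extension of $u$ to $\mathbb R^2$.

Hence $\Omega$ is a $W^{1,p}$-extension domain, and so is its bi-Lipschitz image $\Phi(\Omega)$. This proves Theorem C. ∎
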